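\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Gcd}{Gcd}
\DeclareMathOperator{\Ghd}{Ghd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}
\title[Gorenstein dimension and asymptotic dimension]{Gorenstein dimension and asymptotic dimension of groups}
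\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a countable group $G$ has finite asymptotic dimension if and only if it has finite Gorenstein cohomological dimension over $\Z$ and finite decomposition complexity. In this case the Gorenstein homological dimension is given by the formula $\Ghd_\Z G=\asdim(G\times\Z)-1$, and $\asdim G$ equals $\Ghd_\Z G$ or $\Ghd_\Z G+1$. In particular, a group of finite cohomological dimension $n$ either has asymptotic dimension at most $n+1$ or fails to have finite decomposition complexity. No finite presentation, isoperimetric inequality or bound on torsion is assumed. As an application, the equality $\Gcd_\Z G=\pd_{\Z G}B(G,\Z)$ holds for all countable groups of finite decomposition complexity.
\end{abstract}

\maketitle

\section{Introduction}

Gorenstein dimensions of modules grew out of the work of Auslander and Bridger \cite{AB69}. For a group $G$ and a commutative ring $R$, the \emph{Gorenstein cohomological dimension} $\Gcd_RG$ and the \emph{Gorenstein homological dimension} $\Ghd_RG$ are the Gorenstein projective and the Gorenstein flat dimension of the trivial $RG$-module $R$. They extend the classical dimensions, and they stay finite for many groups with torsion. Their finiteness has good algebraic characterizations; see \cite{ET25} and \cite[Theorem 2.4]{Ren}. Their geometric meaning has mostly been sought in proper actions on finite dimensional contractible complexes; see \cite{BDT09}. In this paper we find it in Gromov's \emph{asymptotic dimension} $\asdim G$ \cite{Gro93}.

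Cohomological dimension is known to bound asymptotic dimension from below, in several settings; see \cite{Dr09, BDGW23, Mar}. For hyperbolic groups the two agree up to the treatment of torsion, by \cite{BM91, BL07}. It has been asked whether they agree for groups with a finite classifying space; see the discussions in \cite{BD08, Dr09}. Some hypothesis is needed, since Sapir \cite{Sap14} constructed a closed aspherical $4$-manifold whose fundamental group has infinite asymptotic dimension. The closest earlier work is that of Dranishnikov \cite{Dr09}. He characterized a finite asymptotic dimension by a cohomology theory built from bounded cochains, and showed that for metric spaces it can exceed the dimension defined by ordinary coarse cohomology. We know of no earlier upper bound in terms of the cohomological dimension that applies to all groups of finite asymptotic dimension.

Our main results are Theorems \ref{thm:main} and \ref{thm:product}. They involve \emph{finite decomposition complexity}, a weakening of finite asymptotic dimension introduced by Guentner, Tessera and Yu \cite{GTY12, GTY13}, which holds for all countable linear groups and all countable elementary amenable groups. We show that a countable group $G$ has finite asymptotic dimension if and only if it has finite decomposition complexity and $\Gcd_\Z G<\infty$. In this case
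$$\Ghd_\Z G\;\leq\;\asdim G\;\leq\;\max\{\Ghd_\Z G,\ \Ghd_\Q G+1\}\;\leq\;\Ghd_\Z G+1,$$
and there is an exact formula
$$\Ghd_\Z G=\asdim(G\times\Z)-1.$$
Thus the comparison of $\asdim$ with $\cd$ is settled up to an error of one, and the error disappears after multiplication by $\Z$. Moreover, for groups of finite virtual cohomological dimension, finite decomposition complexity turns out to be the same condition as finite asymptotic dimension; see Corollary \ref{cor:vcd}. This applies to the groups in the rigidity theorems of \cite{GTY12, RTY14} for aspherical manifolds and finite classifying spaces.

In Section 2 we turn the finiteness of $\Ghd$ into chain homotopies with bounded displacement. On sets of finite asymptotic dimension these can also be given bounded coefficients; see Proposition \ref{prop:bounded}. The proof treats the colours of a cover one after another, a familiar method in controlled algebra; compare \cite{Yu98}.

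Section 3 is the core of the paper. We remove one colour from a cover by means of Hopf's degree theorem, as in Alexandroff's theorem on cohomological dimension and in its asymptotic version \cite{Dr09}. The difficulty is that the obstruction cocycle must have an integral primitive whose size does not depend on the scale, whereas the homotopies of Section 2 have constants that may grow arbitrarily fast. We overcome this by averaging many disjoint copies of the cocycle and then rounding; see Lemma \ref{lem:primitive}.

The characterization of finite asymptotic dimension is deduced in Section 4. It is a large scale analogue of Ancel's theorem on the dimension of $C$-spaces \cite{An85}. A gap phenomenon of the same kind was found by Yamauchi \cite{Yam17} for graphs of large girth. The formula for $G\times\Z$ is proved in Section 5. In Section 6 we return to a conjecture of Biswas \cite[Conjecture 3.4]{Bis21} on bounded functions and to the stable categories studied in \cite{Ren}; see Corollaries \ref{cor:Biswas} and \ref{cor:stable}.

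We do not decide whether the value $\asdim G=\Ghd_\Z G+1$ occurs for some group; see Remark \ref{rem:open}.

\section{Gorenstein dimension and bounded contractions}

Throughout, $G$ is a countable group with a left invariant metric $\dist$ whose balls are finite. Such a metric exists, and the notions below do not depend on its choice. A \emph{family} is a collection of subsets of $G$. Two subsets $E,E'$ are \emph{$w$-disjoint} if $\dist(y,y')>w$ for all $y\in E$ and $y'\in E'$.

A family $\Y$ satisfies $\asdim\Y\leq d$ if for every $w$ there is $D$ with the following property: each $Y\in\Y$ is a union $Y_0\cup\cdots\cup Y_d$, where each $Y_i$ is a union of pairwise $w$-disjoint sets of diameter at most $D$. We call these sets the \emph{pieces of colour $i$}. By definition $\asdim G=\asdim\{G\}$.

A \emph{$d$-dimensional partition of unity} on $Y$ is a collection $F=(F_v)$ of functions $Y\to[0,1]$ with sum $1$, of which at most $d+1$ are non-zero at any point. It has \emph{mesh} at most $D$ if each set $\{F_v>0\}$ has diameter at most $D$. It is \emph{$\varepsilon$-Lipschitz} if $\sum_v|F_v(y)-F_v(y')|\leq\varepsilon\dist(y,y')$. The next lemma is standard \cite{BD08}; we include the proof because we need it for families.

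\begin{lemma}\label{lem:pou}
We have $\asdim\Y\leq d$ if and only if for every $\varepsilon>0$ there is $D$ such that each $Y\in\Y$ has an $\varepsilon$-Lipschitz $d$-dimensional partition of unity of mesh at most $D$.
\end{lemma}

\begin{proof}
Given a cover as above, put $\varphi_E(y)=\max\{0,w/2-\dist(y,E)\}$ for each piece $E$. At any point at most one function of each colour is non-zero, and their sum is at least $w/2$. Dividing by the sum gives an $8(d+1)/w$-Lipschitz partition of unity of mesh at most $D+w$.

Conversely, let $F$ be given and put $\kappa=(d+1)^{-2}$. List the values of $F$ at $y$ as $t_0\geq\cdots\geq t_d\geq t_{d+1}=0$. Since $t_0\geq 1/(d+1)$, we have $t_i-t_{i+1}\geq\kappa$ for some $i$. Give $y$ such a colour $i$, and let $S(y)$ be the set of indices of the $i+1$ largest values. The points with given colour and given $S(y)$ form a piece of diameter at most $D$. If $y,y'$ lie in different pieces of the same colour, take $v\in S(y)\setminus S(y')$ and $v'\in S(y')\setminus S(y)$. Then $F_v-F_{v'}$ is at least $\kappa$ at $y$ and at most $-\kappa$ at $y'$, so $\dist(y,y')\geq2\kappa/\varepsilon$.
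\end{proof}

Let $k$ be $\Z$ or $\Q$. A \emph{weak characteristic module} for $G$ over $k$ is a $k$-flat $kG$-module $A$ of finite flat dimension, together with a $k$-pure monomorphism of $kG$-modules $k\to A$. We use the following known facts.

\begin{theorem}\label{thm:known}
Let $k$ be $\Z$ or $\Q$.
\begin{enumerate}
\item $\Ghd_kG$ is finite if and only if $G$ has a weak characteristic module over $k$. Every such module $A$ satisfies $\fd_{kG}A=\Ghd_kG$. $($See \cite{ET25} and \cite[Section 2]{EGR}.$)$
\item $\Ghd_kG\leq\Gcd_kG\leq\Ghd_kG+1$. $($See \cite[Corollary C]{St}.$)$
\end{enumerate}
\end{theorem}

Tensoring a weak characteristic module with $\Q$ shows that $\Ghd_\Q G\leq\Ghd_\Z G$.

For a set $Y$, let $C_j(Y)$ be the free $k$-module on the tuples $(y_0,\ldots,y_j)$ of points of $Y$, with the usual differential $\partial$. The complex $C_*(G)$ is the bar resolution. For $Y\subseteq G$, let $C_*(Y,r)$ be the subcomplex spanned by the tuples of diameter at most $r$. Each $C_j(G,r)$ is a finitely generated free $kG$-module.

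A linear map $f\colon C_j(Y,r)\to C_i(Y)$ has \emph{reach} at most $t$ if, for each tuple $\sigma$, all vertices occurring in $f(\sigma)$ lie within distance $t$ of the first vertex of $\sigma$. It has \emph{norm} at most $L$ if the absolute values of the coefficients of each $f(\sigma)$ add up to at most $L$. Under composition, bounds on the reach add and bounds on the norm multiply.

\begin{definition}\label{def:bc}
A family $\Y$ is \emph{boundedly contractible above $n$} over $k$ if for all $r$ and $m$ there are $t$ and $L$ with the following property. For each $Y\in\Y$ there are linear maps $h\colon C_j(Y,r)\to C_{j+1}(Y)$, $0\leq j\leq m$, of reach at most $t$ and norm at most $L$, such that $\partial h+h\partial=\mathrm{id}$ in the degrees $n<j\leq m$.
\end{definition}

We begin with a local version. Its point is that the reach does not depend on the size of the set.

\begin{lemma}\label{lem:local}
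Suppose that $\Ghd_kG\leq n$. For all $r$ and $m$ there is $t=t(r,m)$ such that for every $D$ there is $L$ with the following property. Whenever $E\subseteq Y\subseteq G$ and $E$ has diameter at most $D$, there are linear maps $h_E\colon C_j(E,r)\to C_{j+1}(Y)$, $0\leq j\leq m$, of reach at most $t$ and norm at most $L$, such that $\partial h_E+h_E\partial=\mathrm{id}$ in the degrees $n<j\leq m$.
\end{lemma}

\begin{proof}
Let $A$ be a weak characteristic module, and write $1\in A$ for the image of $1\in k$. With the diagonal action, $C_*(G)\otimes_kA$ is a flat resolution of $A$. Since $\fd_{kG}A\leq n$, the module $N=(C_n(G)\otimes A)/\partial(C_{n+1}(G)\otimes A)$ is flat. The map $\sigma\mapsto\sigma\otimes1$ induces a homomorphism from the finitely presented module $C_n(G,r)/\partial C_{n+1}(G,r)$ to $N$. This factors through a free module, and so it lifts to $C_n(G)\otimes A$. We obtain a $kG$-map $\psi\colon C_n(G,r)\to C_n(G)\otimes A$ which vanishes on $\partial C_{n+1}(G,r)$, and such that each $\sigma\otimes1-\psi(\sigma)$ is a boundary.

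Define $kG$-maps $H\colon C_j(G,r)\to C_{j+1}(G)\otimes A$ as follows. For $j<n$ put $H=0$. For $j=n$ choose $H$ with $\partial H(\sigma)=\sigma\otimes1-\psi(\sigma)$. For $j>n$ choose $H$ inductively with
\begin{equation}\label{eq:H}
\partial H(\sigma)=\sigma\otimes1-H(\partial\sigma).
\end{equation}
This is possible because the right side is a cycle; for $j=n+1$ this uses $\psi\partial=0$. There are finitely many orbits of tuples in degrees at most $m$. Hence there is $t_0$ such that all vertices occurring in $H(\sigma)$ lie within $t_0$ of the first vertex of $\sigma$.

Let $T$ be the ball of radius $D$ about the identity. Let $A_T$ be the $k$-submodule of $A$ generated by $1$ and by the coefficients of $H(\sigma)$, where $\sigma$ runs over the finitely many tuples in $T$ of degree at most $m$ and diameter at most $r$. By purity $A_T/k$ is torsion-free, and it is finitely generated. So there is a linear map $\lambda\colon A_T\to k$ with $\lambda(1)=1$. By \eqref{eq:H}, the map $h_T=(\mathrm{id}\otimes\lambda)H$ satisfies the required identity on $C_*(T,r)$. It has reach at most $t_0$ and some finite norm $L$.

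Now let $E\subseteq Y$ be as in the statement, and pick $g\in E$, so that $E\subseteq gT$. Let $\pi\colon G\to Y$ send each point to a nearest point of $Y$. It induces a chain map $\pi_*$ which is the identity on $C_*(Y)$. Then $h_E=\pi_*\,g\,h_T\,g^{-1}$ has the required properties, with $t=2t_0$.
\end{proof}

\begin{proposition}\label{prop:bounded}
Suppose that $\Ghd_kG\leq n$. Then every family $\Y$ of finite asymptotic dimension is boundedly contractible above $n$ over $k$.
\end{proposition}

\begin{proof}
Let $\asdim\Y\leq d$, and fix $r$ and $m$. Put $r_0=r$, and for $0\leq i\leq d$ put $t_i=t(r_i,m)$ and $r_{i+1}=2(r_i+t_i)$. Let $u=\sum_{i=0}^d(r_i+t_i)$. Cover each $Y\in\Y$ by uniformly bounded pieces of $d+1$ colours, those of the same colour being $2u$-disjoint. For a piece $E$, let $E^+$ be its closed $u$-neighbourhood in $Y$. The sets $E^+$ are uniformly bounded, and those of the same colour are disjoint.

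Define $h_i$ on $C_j(Y,r_i)$, $j\leq m$, as follows. If a tuple $\sigma$ lies in $E^+$ for some piece $E$ of colour $i$, let $h_i(\sigma)=h_{E^+}(\sigma)$, with $h_{E^+}$ given by Lemma \ref{lem:local} at the scale $r_i$. Otherwise let $h_i(\sigma)=0$. Put $\varphi_i=\mathrm{id}-\partial h_i-h_i\partial$. This map commutes with $\partial$ and has reach at most $r_i+t_i$, so it takes $C_j(Y,r_i)$ into $C_j(Y,r_{i+1})$. In the degrees $n<j\leq m$ it kills every tuple contained in a set $E^+$ of colour $i$.

Let $\sigma$ be a tuple in $C_j(Y,r)$ with $n<j\leq m$. Its first vertex lies in a piece $E$, of colour $i$ say. All vertices of $\varphi_{i-1}\cdots\varphi_0(\sigma)$ lie in $E^+$, and therefore $\varphi_d\cdots\varphi_0(\sigma)=0$. On the other hand,
$$\mathrm{id}-\varphi_d\cdots\varphi_0=\partial h+h\partial,\qquad\text{where}\quad h=\sum_{i=0}^dh_i\varphi_{i-1}\cdots\varphi_0 .$$
The reach and the norm of $h$ are bounded independently of $Y$.
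\end{proof}

\begin{lemma}\label{lem:cone}
Let $\psi\colon C_j(G,r)\to C_j(G)$, $0\leq j\leq m$, be linear maps of finite reach and norm which commute with $\partial$ and preserve the augmentation. Then $\mathrm{id}-\psi=\partial h+h\partial$ in degrees at most $m$, for linear maps $h$ of finite reach and norm.
\end{lemma}

\begin{proof}
Define $h$ by induction on the degree. For $\sigma=(y_0,\ldots,y_j)$, the chain $\sigma-\psi(\sigma)-h(\partial\sigma)$ is a reduced cycle. Let $h(\sigma)$ be obtained from it by inserting $y_0$ at the front of each tuple.
\end{proof}

Let $B(G,\Z)$ be the ring of bounded functions $G\to\Z$, with the action $(gf)(x)=f(g^{-1}x)$. It is free as an abelian group, and the constants form a direct summand; see \cite[Lemma 3.4]{Ben97}. The following lower bound is a version of known results \cite{Dr09, BDGW23, Mar}.

\begin{proposition}\label{prop:lower}
We have $\Ghd_\Z G\leq\fd_{\Z G}B(G,\Z)\leq\asdim G$.
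\end{proposition}

\begin{proof}
The first inequality follows from Theorem \ref{thm:known}(1). For the second, let $\asdim G\leq d$ and $k=\Z$. Fix $r\geq1$ and $j>d$. Take an $\varepsilon$-Lipschitz $d$-dimensional partition of unity $F$ of finite mesh, with $\varepsilon r<1/(d+1)$ and with no $F_v$ identically zero. Order its indices totally. Choose points $y_v$ with $F_v(y_v)>0$, and label each $y\in G$ by an index $v$ with $F_v(y)\geq1/(d+1)$. If $\sigma$ is a tuple of diameter at most $r$, then $F_v$ is positive at its first vertex for every label $v$ of $\sigma$. So $\sigma$ has at most $d+1$ different labels.

Put $\psi(\sigma)=0$ if two vertices of $\sigma$ have the same label. Otherwise put $\psi(\sigma)=\pm(y_{v_0},\ldots,y_{v_i})$, where $v_0<\cdots<v_i$ are the labels and the sign is that of the permutation which sorts them. Then $\psi$ is a chain map of finite reach and norm which vanishes above degree $d$. By Lemma \ref{lem:cone} there is $h$ of finite reach and norm with $\partial h+h\partial=\mathrm{id}$ on $C_j(G,r)$.

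Write $B=B(G,\Z)$. For tuples $\sigma,\tau$, let $f_{\sigma,\tau}(x)$ be the coefficient of $\tau$ in $x\,h(x^{-1}\sigma)$. Then $f_{\sigma,\tau}\in B$ and $f_{g\sigma,g\tau}=gf_{\sigma,\tau}$. For each $\sigma$, only finitely many $f_{\sigma,\tau}$ are non-zero. Hence $\hat h(\sigma\otimes f)=\sum_\tau\tau\otimes f_{\sigma,\tau}f$ defines $\Z G$-maps. Evaluating at each $x\in G$ shows that $\partial\hat h+\hat h\partial=\mathrm{id}$ on $C_j(G,r)\otimes B$. Since $r$ is arbitrary, $H_j(G,B\otimes M)=0$ for every $\Z G$-module $M$. As $B$ is $\Z$-free, this means that $\Tor_j^{\Z G}(-,B)=0$.
\end{proof}

\section{Reduction of the number of colours}

From now on chains have integer coefficients, unless stated otherwise. A \emph{cochain} is a linear functional on chains, and $\delta x=x\partial$. We write $|x|\leq c$ if $|x(\sigma)|\leq c$ for all tuples $\sigma$ in the domain of $x$. The \emph{support} $\supp x$ is the set of vertices of the tuples on which $x$ is non-zero.

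\begin{definition}\label{def:round}
Let $j\geq1$. A family $\Y$ \emph{admits rounding in degree $j$} if for every $r$ there are $r_1\geq r$ and $u$ with the following property. Let $Y\in\Y$, and let $x$ be a rational cochain on $C_j(Y,r_1)$ which vanishes on $\partial C_{j+1}(Y,r_1)$. Then
$$x=z+\delta\gamma+\eta\qquad\text{on }C_j(Y,r),$$
where $z$ is integral and vanishes on $\partial C_{j+1}(Y,r)$, the cochain $\gamma$ on $C_{j-1}(Y,r)$ is rational, $|\eta|\leq1$, and the supports of $z$ and $\gamma$ lie in the $u$-neighbourhood of $\supp x$.
\end{definition}

\begin{lemma}\label{lem:roundQ}
A family of finite asymptotic dimension admits rounding in every degree $j>\Ghd_\Q G$.
\end{lemma}

\begin{proof}
Let $h$ be a rational contraction at the scale $r$, given by Proposition \ref{prop:bounded}, of reach at most $t$. Put $r_1=\max\{r,2t\}$. Then $x=x(\partial h+h\partial)=\delta(xh)$ on $C_j(Y,r)$. Take $\gamma=xh$, $z=\eta=0$ and $u=t+r$.
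\end{proof}

For two maps of sets $f,f'\colon Y\to Y'$, the prism operator
\begin{equation}\label{eq:prism}
P(y_0,\ldots,y_j)=\sum_{i=0}^j(-1)^i(fy_0,\ldots,fy_i,f'y_i,\ldots,f'y_j)
\end{equation}
satisfies $\partial P+P\partial=f'_*-f_*$. Let $\omega$ be the $m$-cochain on $\{0,\ldots,m\}$ whose value on $(i_0,\ldots,i_m)$ is the sign of this tuple if it is a permutation, and $0$ otherwise. It is a cocycle, namely the orientation cocycle of the simplex $\Delta^m$.

In the next lemma it is essential that the bound in (2) does not depend on $r$.

\begin{lemma}\label{lem:primitive}
Let $m\geq2$. Suppose that $\Y$ is boundedly contractible above $m-1$ over $\Z$ and admits rounding in degree $m-1$. Then for every $r$ there is $w_0$ with the following property. Whenever $Y\in\Y$ is written as a union $Y_0\cup\cdots\cup Y_m$, there are a map $\ell\colon Y\to\{0,\ldots,m\}$ and an integral cochain $b$ on $C_{m-1}(Y,r)$ such that
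\begin{enumerate}
\item $\dist(y,Y_{\ell(y)})\leq w_0$ for all $y\in Y$;
\item $\delta b=\ell^*\omega$ on $C_m(Y,r)$, and $|b|\leq2m+2$;
\item every point of $\supp b$ lies within distance $w_0$ of every $Y_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_1$ and $u$ be given by Definition \ref{def:round}. Let $h$ be an integral contraction at the scale $r_1$, with $\partial h+h\partial=\mathrm{id}$ in degree $m$, of reach at most $t$ and norm at most $L$. Put $\rho=\max\{1,r_1,2t\}$ and $s=5\rho$, and choose a positive integer $M\geq L$. These numbers do not depend on $Y$ or on the sets $Y_i$. Write $W(a)$ for the set of points of $Y$ within distance $a$ of every $Y_i$. The distance to the empty set is understood to be infinite.

\emph{Step 1: disjoint copies of the cocycle.} For $1\leq j\leq M$, let $\ell_j(y)\in\{0,\ldots,m\}$ be the first position at which the list
$$\dist(y,Y_0)+js,\quad\dist(y,Y_1),\quad\ldots,\quad\dist(y,Y_m)$$
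attains its minimum. Since $y$ lies in some $Y_i$, this minimum is at most $Ms$. Thus
\begin{equation}\label{eq:label}
\dist(y,Y_{\ell_j(y)})\leq Ms .
\end{equation}
Put $c_j=\ell_j^*\omega$. Let $\sigma$ be a tuple of diameter at most $\rho$ with first vertex $y$, and suppose that $c_j(\sigma)\neq0$. Then $\sigma$ has a vertex with $\ell_j=0$ and a vertex with $\ell_j=1$. Comparing the first two entries of the list at these vertices gives
$$\bigl|\dist(y,Y_1)-\dist(y,Y_0)-js\bigr|\leq2\rho .$$
As $s>4\rho$, this holds for at most one $j$. Hence the cocycle $\bar c=\frac1M\sum_jc_j$ satisfies $|\bar c|\leq1/M$ on $C_m(Y,\rho)$.

Let $P_j$ be the prism operator \eqref{eq:prism} for $f=\ell_j$ and $f'=\ell_1$. The $(m-1)$-cochain $a_j=\omega P_j$ satisfies $\delta a_j=c_1-c_j$ and $|a_j|\leq m$. If $c_j$ or $a_j$ is non-zero on a tuple, then every $i$ occurs as a value of $\ell_j$ or $\ell_1$ on that tuple. By \eqref{eq:label}, the restrictions of $c_j$ and $a_j$ to tuples of diameter at most $\rho$ are supported in $W(Ms+\rho)$.

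\emph{Step 2: two primitives.} On $C_{m-1}(Y,r_1)$ define
$$b_0=c_1h,\qquad\beta=\frac1M\sum_{j=1}^Ma_j+\bar c\,h .$$
Every $m$-cocycle $c$ on $Y$ satisfies $\delta(ch)=c$ on $C_m(Y,r_1)$. Therefore $\delta b_0=\delta\beta=c_1$ on $C_m(Y,r_1)$. The cochain $b_0$ is integral. The tuples occurring in the values of $h$ have diameter at most $\rho$, so
$$|\beta|\leq m+L/M\leq m+1 .$$
Both $b_0$ and $\beta$ are supported in $W(Ms+3\rho)$.

\emph{Step 3: rounding.} Apply Definition \ref{def:round} to $x=\beta-b_0$, and write $x=z+\delta\gamma+\eta$ on $C_{m-1}(Y,r)$. Split $\gamma=\lfloor\gamma\rfloor+\{\gamma\}$ into its integral and fractional parts, tuple by tuple. Put
$$b=b_0+z+\delta\lfloor\gamma\rfloor=\beta-\eta-\delta\{\gamma\}.$$
The first expression shows that $b$ is integral, that $\delta b=c_1$ on $C_m(Y,r)$, and that $b$ is supported in $W(Ms+4\rho+u)$. The second shows that $|b|\leq(m+1)+1+m$. Take $\ell=\ell_1$ and $w_0=Ms+4\rho+u$.
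\end{proof}

We give a simplicial complex the $\ell^1$-metric on barycentric coordinates. The following is Hopf's extension theorem with a uniform Lipschitz constant.

\begin{lemma}\label{lem:Hopf}
For each $m\geq2$ there is $\Lambda\geq2$ with the following property. Let $K$ be a simplicial complex of dimension at most $m$ with totally ordered vertices, and let $\lambda\colon K\to\Delta^m$ be a simplicial map. Let $b$ be an integral simplicial $(m-1)$-cochain on $K$ with $\delta b=\lambda^*\omega$ and $|b|\leq2m+2$. Then there is a $\Lambda$-Lipschitz map $\Phi\colon|K|\to\partial\Delta^m$ which agrees with $\lambda$ on every simplex on whose $(m-1)$-dimensional faces $b$ vanishes.
\end{lemma}

\begin{proof}
The map $\lambda$ sends the $(m-1)$-skeleton into the sphere $\partial\Delta^m$. Put $\Phi=\lambda$ on the $(m-2)$-skeleton. On an $(m-1)$-simplex $\sigma$, let $\Phi$ be a piecewise linear map to $\partial\Delta^m$ which agrees with $\lambda$ on $\partial\sigma$ and has difference degree $-b(\sigma)$ relative to $\lambda$. If $b(\sigma)=0$, take $\Phi=\lambda$.

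For an $m$-simplex $\tau$, the map $\lambda|_{\partial\tau}$ has degree $\lambda^*\omega(\tau)$. So $\Phi|_{\partial\tau}$ has degree $\lambda^*\omega(\tau)-\delta b(\tau)=0$, and it has a piecewise linear extension $\tau\to\partial\Delta^m$. If $b$ vanishes on all faces of $\tau$, then $\lambda^*\omega(\tau)=0$. In that case $\lambda(\tau)\subseteq\partial\Delta^m$, and we take $\Phi=\lambda$ on $\tau$.

Identify each simplex with a standard simplex by the ordering. All these choices can be made to depend only on the list of the values of $\lambda$ on the vertices and of $b$ on the faces. There are finitely many such lists. Hence $\Phi$ is $\Lambda_0$-Lipschitz on each simplex, where $\Lambda_0\geq1$ depends only on $m$.

Let $x,x'\in|K|$ and $\theta=\|x-x'\|/2$. If $\theta=1$, then $\|\Phi x-\Phi x'\|\leq2=\|x-x'\|$. If $\theta<1$, the coordinatewise minimum $\mu$ of $x$ and $x'$ has norm $1-\theta$. The point $\mu/(1-\theta)$ lies in the carriers of both $x$ and $x'$, at distance at most $2\theta$ from each. Thus $\Lambda=2\Lambda_0$ will do.
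\end{proof}

\begin{proposition}\label{prop:reduce}
Let $m\geq2$ and $m>\Ghd_\Z G$. Suppose that $\asdim\Y\leq m$ and that $\Y$ admits rounding in degree $m-1$. Then $\asdim\Y\leq m-1$.
\end{proposition}

\begin{proof}
Let $\varepsilon>0$. All constants below are independent of $Y\in\Y$. By Lemma \ref{lem:pou}, $Y$ has an $\varepsilon$-Lipschitz $m$-dimensional partition of unity $F$ of mesh at most $r/2$, for some $r$. Let $K$ be its nerve. Its simplices are the non-empty sets of indices $v$ for which the functions $F_v$ are all positive at some point. We view $F$ as an $\varepsilon$-Lipschitz map $Y\to|K|$. Order the vertices of $K$ and choose points $y_v$ with $F_v(y_v)>0$. Each simplex of $K$ then gives a tuple $(y_v)$ of diameter at most $r$.

By Proposition \ref{prop:bounded}, Lemma \ref{lem:primitive} applies. Let $w_0$ be the constant it gives for $r$, and put $w_1=w_0+r$ and $w=2w_1+1/\varepsilon$. Write $Y=Y_0\cup\cdots\cup Y_m$, where each $Y_i$ is a union of pairwise $w$-disjoint pieces of diameter at most $D$. Let $\ell$ and $b$ be given by Lemma \ref{lem:primitive}. Pulling them back along $v\mapsto y_v$, we obtain a simplicial map $\lambda$ and a cochain on $K$ as in Lemma \ref{lem:Hopf}. Let $\Phi$ be the resulting map, and put
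$$\Psi=(\Psi_0,\ldots,\Psi_m)=\Phi F\colon Y\longrightarrow\partial\Delta^m .$$
This map is $\Lambda\varepsilon$-Lipschitz.

We claim that $\Psi_i(y)>0$ implies $\dist(y,Y_i)\leq w_1$. Let $\tau$ be the carrier of $F(y)$. For each vertex $v$ of $\tau$ we have $\dist(y,y_v)\leq r$. If $b$ vanishes on the $(m-1)$-dimensional faces of $\tau$, then $\Phi=\lambda$ on $\tau$. So $i=\ell(y_v)$ for some vertex $v$ of $\tau$, and the claim follows from Lemma \ref{lem:primitive}(1). Otherwise some $y_v$ lies in $\supp b$, and it follows from Lemma \ref{lem:primitive}(3).

For a piece $E$ of colour $i$, put $F'_E(y)=\Psi_i(y)$ if $\dist(y,E)\leq w_1$, and $F'_E(y)=0$ otherwise. By the claim and the inequality $w>2w_1$, this is a partition of unity. Its mesh is at most $D+2w_1$. It is $(m-1)$-dimensional, since $\Psi$ takes values in $\partial\Delta^m$. Two points at distance at most $1/\varepsilon$ cannot be within $w_1$ of different pieces of the same colour. For such points $\|F'(y)-F'(y')\|=\|\Psi(y)-\Psi(y')\|$. For all other pairs, $\|F'(y)-F'(y')\|\leq2\leq\Lambda\varepsilon\dist(y,y')$. So $F'$ is $\Lambda\varepsilon$-Lipschitz. Since $\Lambda$ depends only on $m$, Lemma \ref{lem:pou} completes the proof.
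\end{proof}

\section{Finiteness of asymptotic dimension of groups}

We recall the definition from \cite{GTY12, GTY13}. A family $\mathcal X$ is \emph{$w$-decomposable} over a family $\Y$ if each member of $\mathcal X$ is the union of two sets, each of which is a union of pairwise $w$-disjoint members of $\Y$. The families of \emph{finite decomposition complexity} form the smallest class $\mathfrak D$ with two properties. First, $\mathfrak D$ contains the families of uniformly bounded sets. Second, $\mathfrak D$ contains $\mathcal X$ whenever, for every $w$, the family $\mathcal X$ is $w$-decomposable over some member of $\mathfrak D$. The group $G$ has finite decomposition complexity if $\{G\}\in\mathfrak D$. This holds whenever $\asdim G<\infty$; see \cite[Theorem 4.1]{GTY13}.

\begin{proposition}\label{prop:families}
Suppose that $\Ghd_\Z G<\infty$, and put $N=\max\{\Ghd_\Z G,\Ghd_\Q G+1\}$. If a family of subsets of $G$ has finite asymptotic dimension, or finite decomposition complexity, then its asymptotic dimension is at most $N$.
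\end{proposition}

\begin{proof}
Let $\asdim\Y\leq m$ with $m>N$. Then $m\geq2$, $m>\Ghd_\Z G$ and $m-1>\Ghd_\Q G$. By Lemma \ref{lem:roundQ} and Proposition \ref{prop:reduce}, we have $\asdim\Y\leq m-1$. Repeating this step proves the first case.

Let $\mathfrak A$ be the class of families of asymptotic dimension at most $N$. It contains the families of uniformly bounded sets. Suppose that, for every $w$, the family $\mathcal X$ is $w$-decomposable over some $\Y\in\mathfrak A$. Cover the members of $\Y$ by uniformly bounded pieces of $N+1$ colours, those of the same colour being $w$-disjoint. This gives covers of the same kind for the members of $\mathcal X$, with $2(N+1)$ colours. So $\asdim\mathcal X\leq2N+1$, and $\mathcal X\in\mathfrak A$ by the first case. Therefore $\mathfrak D\subseteq\mathfrak A$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a countable group. The following are equivalent:
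\begin{enumerate}
\item $\asdim G$ is finite.
\item $G$ has finite decomposition complexity and $\Gcd_\Z G$ is finite.
\item $G$ has finite decomposition complexity and $\Ghd_\Z G$ is finite.
\end{enumerate}
If these conditions hold, then
$$\Ghd_\Z G\leq\asdim G\leq\max\{\Ghd_\Z G,\ \Ghd_\Q G+1\}.$$
In particular, $\asdim G$ equals $\Ghd_\Z G$ or $\Ghd_\Z G+1$, and it differs from $\Gcd_\Z G$ by at most one. If $\Ghd_\Q G<\Ghd_\Z G$, then $\asdim G=\Ghd_\Z G$.
\end{theorem}

\begin{proof}
Conditions (2) and (3) are equivalent by Theorem \ref{thm:known}(2). The implication (1)$\Rightarrow$(3) and the lower bound follow from \cite[Theorem 4.1]{GTY13} and Proposition \ref{prop:lower}. The implication (3)$\Rightarrow$(1) and the upper bound follow from Proposition \ref{prop:families}. The last assertions follow from $\Ghd_\Q G\leq\Ghd_\Z G$ and Theorem \ref{thm:known}(2).
\end{proof}

Recall that $\Gcd_\Z G=\vcd G$ whenever the latter is finite, and that $\Ghd_\Z G=\Gcd_\Z G$ for groups of type $FP_\infty$; see \cite[Proposition 3.5 and Theorem 3.1]{EGR}. Since $\Ghd_\Q G\leq\cd_\Q G$, we obtain the following.

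\begin{corollary}\label{cor:vcd}
Let $G$ be a countable group with $\vcd G=n<\infty$. Then $G$ has finite decomposition complexity if and only if $\asdim G<\infty$, if and only if $\asdim G\leq n+1$. If these conditions hold and $G$ is of type $FP_\infty$, then $\asdim G\in\{n,n+1\}$, with $\asdim G=n$ whenever $\cd_\Q G<n$.
\end{corollary}

\begin{example}\label{eg:manifold}
Let $G$ be the fundamental group of a closed aspherical $n$-manifold. Then either $\asdim G\in\{n,n+1\}$, or $G$ does not have finite decomposition complexity. Sapir's manifold \cite{Sap14} shows that the second case occurs for $n=4$. So decomposition complexity cannot be omitted from Theorem \ref{thm:main}. Even in this example, Proposition \ref{prop:families} shows that every subset of $G$ has asymptotic dimension at most $5$ or equal to $\infty$.
\end{example}

\begin{example}\label{eg:linear}
Countable linear groups have finite decomposition complexity \cite{GTY12}. Hence such a group has finite Gorenstein cohomological dimension over $\Z$ if and only if it has finite asymptotic dimension, whatever its torsion.

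The group $\mathrm{Out}(F_n)$, $n\geq2$, is of type $FP_\infty$ and has virtual cohomological dimension $2n-3$ \cite{CV86}. If it has finite decomposition complexity, then its asymptotic dimension is $2n-3$ or $2n-2$.
\end{example}

\section{Products with the infinite cyclic group}

In the proof of Theorem \ref{thm:main}, the reduction stops only because rounding may fail in the top degree. In $\Gamma=G\times\Z$ the rounding error can be spread along the second factor. We give $\Gamma$ the sum metric.

\begin{lemma}\label{lem:GhdZ}
If $\Ghd_\Z G=n<\infty$, then $\Ghd_\Z(G\times\Z)=n+1$.
\end{lemma}

\begin{proof}
Let $A$ be a weak characteristic module for $G$, and let a generator $g$ of $\Z$ act trivially on it. The exact sequence
$$0\longrightarrow\mathrm{Ind}_G^\Gamma A\xrightarrow{\ g-1\ }\mathrm{Ind}_G^\Gamma A\longrightarrow A\longrightarrow0$$
shows that $\fd_{\Z\Gamma}A\leq n+1$. Choose a right $\Z G$-module $M$ with $\Tor_n^{\Z G}(M,A)\neq0$, and let $g$ act trivially on $M$. Then $g-1$ induces the zero map on $\Tor_*^{\Z\Gamma}(M,\mathrm{Ind}_G^\Gamma A)=\Tor_*^{\Z G}(M,A)$. Hence $\Tor_{n+1}^{\Z\Gamma}(M,A)\neq0$. Now apply Theorem \ref{thm:known}(1).
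\end{proof}

\begin{lemma}\label{lem:roundZ}
Suppose that $\asdim G<\infty$ and $\Ghd_\Z G=n$. Then $\{G\times\Z\}$ admits rounding in degree $n+1$.
\end{lemma}

\begin{proof}
Fix $r$. Proposition \ref{prop:bounded} gives integral maps $\varphi=\mathrm{id}-\partial h_0-h_0\partial\colon C_j(G,r)\to C_j(G,r')$, $j\leq n+2$, for some $r'$. They have finite reach and norm, commute with $\partial$, preserve the augmentation, and vanish in degrees $n+1$ and $n+2$.

Let $I_*$ be the cellular chain complex of the real line, with vertices $[p]$ and edges $[p,p+1]$ for $p\in\Z$. For any $p,q$, write $[p,q]$ for the $1$-chain with boundary $[q]-[p]$. The Alexander--Whitney formula gives a chain map $\Theta\colon C_*(\Gamma,r)\to C_*(G,r')\otimes I_*$ in degrees at most $n+2$, namely
$$\Theta\bigl((g_0,p_0),\ldots,(g_j,p_j)\bigr)=\varphi(g_0,\ldots,g_j)\otimes[p_j]+\varphi(g_0,\ldots,g_{j-1})\otimes[p_{j-1},p_j],$$
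where the second term is absent for $j=0$. It vanishes in degree $n+2$, and in degree $n+1$ it takes values in $C_n(G,r')\otimes I_1$. Let $L$ be a positive integer which bounds the sum of the absolute values of the coefficients of $\Theta(\sigma)$, for all tuples $\sigma$.

There is also a chain map $\Xi\colon C_*(G)\otimes I_*\to C_*(\Gamma)$. For a tuple $\tau$ of degree $j$, it sends $\tau\otimes[p]$ to the copy of $\tau$ at height $p$. It sends $\tau\otimes[p,p+1]$ to $(-1)^jP(\tau)$, where $P$ is the prism operator \eqref{eq:prism} for the inclusions at heights $p$ and $p+1$. By Lemma \ref{lem:cone}, applied to $\Gamma$, we have $\mathrm{id}-\Xi\Theta=\partial h+h\partial$ with $h$ of finite reach $t$. Put $r_1=\max\{r,r'+1,2t\}$.

Let $x$ be a rational cochain on $C_{n+1}(\Gamma,r_1)$ which vanishes on $\partial C_{n+2}(\Gamma,r_1)$. Let $y$ be the restriction of $x\,\Xi$ to $C_n(G,r')\otimes I_1$. Then
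$$x=y\Theta+\delta(xh)\qquad\text{on }C_{n+1}(\Gamma,r).$$
Cut the line at the multiples of $L$ into blocks of $L$ edges. For each tuple $\tau$ in $C_n(G,r')$ and each block, let $T$ be the sum of the numbers $y(\tau\otimes e)$ over the edges $e$ of the block. Put $z'(\tau\otimes e)=\lfloor T\rfloor$ for the first edge of the block, and $z'(\tau\otimes e)=0$ for the others. Put $\eta'(\tau\otimes e)=(T-\lfloor T\rfloor)/L$ for all edges of the block.

For fixed $\tau$, the values of $y-z'-\eta'$ add up to zero on each block. So there is a functional $\gamma'$ on $C_n(G,r')\otimes I_0$, vanishing on $\tau\otimes[p]$ when $L$ divides $p$, such that
$$y-z'-\eta'=\gamma'\partial\qquad\text{on }C_n(G,r')\otimes I_1 .$$
Here $\gamma'$ is extended by zero to $C_{n-1}(G,r')\otimes I_1$. Put
$$z=z'\Theta,\qquad\gamma=xh+\gamma'\Theta,\qquad\eta=\eta'\Theta .$$
Then $x=z+\delta\gamma+\eta$ and $|\eta|\leq1$. The cochain $z$ is integral. It vanishes on $\partial C_{n+2}(\Gamma,r)$, since $\Theta\partial=\partial\Theta=0$ in degree $n+2$. Finally, if $y(\tau\otimes-)$ vanishes on a block, then so do $z'(\tau\otimes-)$ and $\gamma'(\tau\otimes-)$. Hence the supports of $z$ and $\gamma$ lie in a neighbourhood of $\supp x$ whose radius does not depend on $x$.
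\end{proof}

\begin{theorem}\label{thm:product}
Let $G$ be a countable group of finite decomposition complexity, for instance a countable group of finite asymptotic dimension. Then
$$\asdim(G\times\Z)=\Ghd_\Z G+1 .$$
\end{theorem}

\begin{proof}
If $\Ghd_\Z G=\infty$, then $\asdim(G\times\Z)\geq\asdim G=\infty$ by Proposition \ref{prop:lower}. Let $\Ghd_\Z G=n<\infty$. By Theorem \ref{thm:main}, $\asdim G$ is finite, and hence so is $\asdim\Gamma$. By Lemma \ref{lem:GhdZ} and Theorem \ref{thm:main} for $\Gamma$, we have $n+1\leq\asdim\Gamma\leq n+2$. By Lemma \ref{lem:roundZ}, Proposition \ref{prop:reduce} applies to $\{\Gamma\}$ with $m=n+2$. It gives $\asdim\Gamma\leq n+1$.
\end{proof}

\begin{corollary}\label{cor:Morita}
Let $G$ be a group of type $FP_\infty$ with $\vcd G<\infty$ and $\asdim G<\infty$. Then $\asdim(G\times\Z)=\vcd G+1$. Consequently, $\asdim G=\vcd G$ if and only if $\asdim(G\times\Z)=\asdim G+1$.
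\end{corollary}

\begin{remark}\label{rem:open}
By Theorem \ref{thm:product}, a group of finite asymptotic dimension satisfies $\asdim G=\Ghd_\Z G+1$ exactly when $\asdim(G\times\Z)=\asdim G$. Dranishnikov \cite{Dr09} constructed a metric space $X$ of bounded geometry and finite asymptotic dimension with $\asdim(X\times\mathbb R)=\asdim X$. We do not know whether a group can behave in this way. Nor do we know whether finite decomposition complexity can be weakened to Yu's property A in Theorem \ref{thm:main}.
\end{remark}

\section{Cofibrant modules and stable categories}

For a commutative ring $R$, put $B(G,R)=B(G,\Z)\otimes_\Z R$. Biswas \cite[Conjecture 3.4]{Bis21} conjectured that $\Gcd_RG=\pd_{RG}B(G,R)$ whenever $R$ has finite global dimension. The left side is always at most the right side \cite[Proposition 5.2]{Ren}. Equality holds if the right side is finite and $R$ is \emph{Gorenstein regular}, that is, of finite Gorenstein global dimension \cite[Corollary 5.3]{Ren}.

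\begin{corollary}\label{cor:Biswas}
Let $G$ be a countable group of finite decomposition complexity. Then $\Gcd_\Z G=\pd_{\Z G}B(G,\Z)$. If this number is finite, then for every commutative Gorenstein regular ring $R$ we have
$$\Gcd_RG=\pd_{RG}B(G,R)\leq\asdim G+1<\infty .$$
\end{corollary}

\begin{proof}
If $\Gcd_\Z G=\infty$, there is nothing to prove. Otherwise $d=\asdim G$ is finite by Theorem \ref{thm:main}, and $\fd_{\Z G}B(G,\Z)\leq d$ by Proposition \ref{prop:lower}. Flat modules over the countable ring $\Z G$ have projective dimension at most one \cite{Sim74}. So $B(G,\Z)$ has a projective resolution of length $d+1$. This resolution splits over $\Z$, and tensoring it with $R$ gives $\pd_{RG}B(G,R)\leq d+1$. Now apply \cite[Corollary 5.3]{Ren}.
\end{proof}

An $RG$-module $M$ is \emph{cofibrant} in the sense of Benson \cite{Ben97} if $M\otimes_RB(G,R)$ is projective. We use the notation of \cite[Section 6]{Ren} for the associated categories. The equivalences below are obtained there for groups of type $\Phi_R$ and for $\mathrm{LH}\mathfrak F$-groups of type $FP_\infty$.

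\begin{corollary}\label{cor:stable}
Let $G$ be a countable group of finite decomposition complexity with $\Gcd_\Z G<\infty$, and let $R$ be a commutative ring of finite global dimension. Then the Gorenstein projective $RG$-modules are exactly the cofibrant ones, and
$$\begin{aligned}
\mathrm{Ho}(\mathcal Fib)&\simeq\mathrm{StMod}(RG)\simeq\underline{\mathcal Cof}(RG)=\underline{\mathcal{GP}}(RG)\\
&\simeq\mathrm D_{sg}(RG)\simeq\mathrm K_{tac}(RG\text{-}\mathrm{Proj})=\mathrm K_{ac}(RG\text{-}\mathrm{Proj}).
\end{aligned}$$
\end{corollary}

\begin{proof}
Cofibrant modules are Gorenstein projective by \cite[Proposition 5.2]{Ren}. Conversely, let $M$ be Gorenstein projective. It is Gorenstein projective over $R$ by \cite[Lemma 2.1]{Ren}, and hence $R$-projective. By Corollary \ref{cor:Biswas}, $B(G,R)$ has a projective resolution of finite length. Tensoring it with $M$ shows that $M\otimes_RB(G,R)$ has finite projective dimension. So $M$ is cofibrant by \cite[Lemma 5.4]{Ren}. Moreover, $RG$ is Gorenstein regular by Corollary \ref{cor:Biswas} and \cite[Theorem 2.4]{Ren}. These are the only two properties of $G$ used in the proof of \cite[Corollary 6.9]{Ren}, which gives the equivalences.
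\end{proof}

\end{document}
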